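# Continuity and finiteness of the radius of convergence of $p$-adic connections in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Poineau and Pulita proved that the radii of convergence of a connection on a Berkovich curve are continuous and controlled by a locally finite graph. We prove continuity and finiteness in every dimension. The logarithm of the radius of convergence of an integrable connection is a model function, and all generic subsidiary radii are continuous and semialgebraic. We also show that the non-generic higher radii need not be piecewise log-linear in dimension two. The same construction answers the super-harmonicity question on curves in the negative.

## 1. Introduction

### 1.1. Previous results

Let $K$ be a complete non-archimedean field of characteristic $0$.

On curves, Baldassarri [Bal] proved that the radius of convergence of a connection is continuous. Pulita [Pul] and Poineau–Pulita [PP2] proved that all the radii are continuous and piecewise log-linear, and that they factor through a locally finite graph. Kedlaya [Ke2] gave another proof and showed that the graph avoids points of type 4.

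In higher dimension, Baldassarri and Di Vizio [BDV] defined the radius of convergence and proved that it is upper semicontinuous. Kedlaya and Xiao [KX] proved that the generic radii are piecewise log-linear on the skeleton of a polyannulus. In residue characteristic $0$, the analogous finiteness of irregularity belongs to the theory of good formal structures of Kedlaya and Mochizuki [Ke5, Moc]. To my knowledge, in residue characteristic $p$ neither continuity nor finiteness on the whole space was known in any dimension $\ge 2$.

### 1.2. New results

Radii are unchanged by extension of scalars. Except in Theorem D, we therefore assume that **$K$ is algebraically closed and spherically complete, with $|K^\times|=\mathbb R_{>0}$.**

Spaces are separated, and "smooth" includes "without boundary". We write $\mathbb D$ for the closed unit disc and $\eta$ for its Gauss point.

A real function on an analytic space is *piecewise linear* (PL) if it is locally of the form
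$$\tfrac1n\big(\log\max_i|g_i|-\log\max_j|h_j|\big),$$
where $(g_i)$ and $(h_j)$ are finite families of analytic functions, each without a common zero. On a compact space these are the model functions. *Semilinear* means described by finitely many linear inequalities with rational coefficients and real constant terms.

Let $X$ be smooth, with étale coordinates $t_1,\dots,t_d$. Let $M$ be a vector bundle of rank $r$ on $X$ with an integrable connection. Let $U\subset X$ be an affinoid domain with units $\ell_1,\dots,\ell_d$ such that
$$\|\ell^\alpha\partial^\alpha g/\alpha!\|_U\le\|g\|_U\qquad(g\in\mathcal O(U),\ \alpha\in\mathbb N^d).$$
This holds for the charts of a smooth model, with $\ell_i=1$. It also holds for those of a strictly semistable model, with $\ell_i=t_i$ in the logarithmic directions.

After extending scalars to make $x\in U$ rational, Taylor's formula gives open polydiscs in $U$:
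$$D(x,\rho)=\{|t_i-t_i(x)|<\rho_i|\ell_i(x)|\},\qquad\rho\in(0,1]^d.$$

* The radius $R_j(x)$ is the supremum of the $\theta\le1$ for which $M$ has $r-j+1$ independent horizontal sections on $D(x,(\theta,\dots,\theta))$. Thus $R_1$ is the radius of convergence.
* For $\rho\in(0,1)^d$, let $x_\rho$ be the Gauss point of $D(x,\rho)$. The *generic radius* $\mathcal R_j(x,\rho)$ is defined in the same way, using the polydiscs $D(x_\rho,\theta\rho)$.

**Theorem A.**

1. *The function $\log R_1$ is PL on $U$. In particular it is continuous.*
2. *The functions $\mathcal R_j$ are continuous on $U\times(0,1)^d$. Locally on $U$ there are finitely many analytic functions $g_k$ such that every $\log\mathcal R_j(x,\rho)$ is a semilinear function of the $\log|g_k(x)|$ and the $\log\rho_i$. Triviality of $M$ on $D(x,\rho)$ is a semilinear condition on the same quantities.*

If $X$ is a quasi-projective variety, it follows from [HL, Theorem 11.1.1 and Chapter 14] that $R_1$ factors through a strong deformation retraction of $U$ onto a finite polyhedron. This is the analogue of the controlling graph.

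The continuity statements hold over any $K$ and only require $M$ to be defined on $U$. The finiteness statements are proved over the enlarged field, and they use the extension of $M$ to $X$.

Theorem A follows from a statement on isomonodromic families.

**Theorem B.** *Let $Y$ be smooth. Let $M$ be an integrable connection on a neighbourhood of $\{(y,\eta):y\in Y\}$ in $Y\times\mathbb A^1$. Then the logarithms of all the generic radii of the fibre $M_y$ at $\eta$ are PL functions of $y$.*

The connection in the $Y$-direction is essential. The equation $T\,dv/dT=yv$ has maximal radius exactly for $y\in\mathbb Z_p$; see [Ke3] on this fractal behaviour.

Frobenius descent exhibits the radii as uniform limits of PL functions, of a priori unbounded complexity. We show that their partial sums are plurisubharmonic and that integrability bounds the denominators of their slopes. The following theorem, whose terms are defined in §§2–3, then bounds their complexity. For convex functions on $\mathbb R^n$, a related result is [KT].

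**Theorem C.** *Let $V\subset\mathbb A^n$ be a smooth closed subvariety and let $N\ge1$. Consider the finite-valued definable plurisubharmonic functions $u$ of degree at most $N$ on $V$ such that $Nu$ is integral. Their restrictions to $V\cap\mathbb D^n$ are uniformly definable.*

Finally, [PP2, §3.1] asks whether the partial heights $\log(R_1\cdots R_j)$ on a curve are always super-harmonic, and whether the radii are log-linear at points of type 3. See also [PP5, Remark 2.4.10], and [PP4] for super-harmonicity outside an exceptional set. Both answers are negative, and the same phenomenon limits Theorem A(1) to the first radius.

**Theorem D.** *Work over $\mathbb Q_p$.*

1. *For each real $R>1$ there is an analytic connection of rank $3$ on $\mathbb A^1$ whose unnormalised radii at the Gauss point of radius $\rho>1$ are*
$$|p|^{1/(p-1)}/\rho,\qquad\rho,\qquad\max(\rho,R).$$
*For $R\notin p^{\mathbb Q}$, the total height thus has Laplacian $+1$ at a point of type 3.*
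2. *There is an integrable analytic connection of rank $3$ on $\mathbb A^1\times\mathbb G_m$ for which $\log R_3$ is strictly concave along a segment.*

## 2. Definable functions

*Definable* means first-order definable, with parameters, in the valued field $K$ with value sort $\mathbb R\cup\{-\infty\}$. By quantifier elimination, definable sets and real functions are semilinear in the real variables and in finitely many $\log|g|$, with $g$ a polynomial.

This description extends them to points over any valued extension of $K$, and so to Berkovich points. A first-order statement holds in $K$ if and only if it holds in a given algebraically closed valued extension. We call this *transfer*.

A family is *uniformly definable* if its members are given by one formula with varying parameters. Any fixed first-order construction preserves this property.

Every point of a smooth space has arbitrarily small neighbourhoods of the form $V\cap\mathbb D^n$, with $V\subset\mathbb A^n$ a smooth variety and the point in the open unit polydisc. Indeed, étale germs over affine space are algebraic by [Ber, Theorem 3.4.1] and Krasner's lemma. One then adds to the coordinates the rational functions that cut out a basic neighbourhood.

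**Lemma 2.1.** *Let a set $S$ and continuous real functions $v_1,\dots,v_k$ on $S^{\rm an}$ vary in a uniformly definable family. Then the continuous functions $u$ with $u(x)\in\{v_1(x),\dots,v_k(x)\}$ for all $x\in S^{\rm an}$ are uniformly definable.*

*Proof.* Partition $S^{\rm an}$ according to which of the $v_j$ are equal. On each connected component of a piece, $u$ equals one $v_j$.

By [HL, Theorem 11.7.1 and §14.1], the members of a uniformly definable family admit uniformly definable deformation retractions onto semilinear sets. Their components are therefore bounded in number and uniformly definable. ∎

**Lemma 2.2.** *A uniform limit of a uniformly definable sequence of real functions is definable.*

*Proof.* Write $u_n=\Phi(\cdot,c_n)$, and let $c$ be the class of $(c_n)$ in a nonprincipal ultrapower. All types over our field $K$ are definable [CD]. So the set of pairs $(x,a)$, with $x$ a $K$-point, $a\in\mathbb R$ and $\Phi(x,c)\le a$, is definable in $K$.

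The infimum of its fibre over $x$ is $\lim u_n(x)$. By transfer, $u_n$ converges to this definable function at Berkovich points too. ∎

**Lemma 2.3.** *On an affinoid domain of an affine variety, a real function is PL if and only if it is continuous and definable.*

*Proof.* For the direct implication, approximate analytic functions locally by rational functions and use compactness.

Conversely, let $u=\Phi(\log|g_1|,\dots,\log|g_m|)$ be continuous. Then $\Phi$ is continuous on the compact semilinear image of the domain in $[-\infty,\infty)^m$. Consider its oscillation over pairs of points that agree after truncation from below at $-c$. This is a semilinear function of $c$ tending to $0$, so it vanishes for large $c$.

Thus $u$ is a continuous semilinear function of the PL functions $\max(\log|g_j|,-c)$. On a compact semilinear set, such a function is a maximum of minima of affine functions with rational slopes. ∎

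For a valued extension $F/K$ of any rank, write $\Gamma_F\supset\mathbb R$ for the additive value group and $F^h$ for the henselisation. Call $F$ *Abhyankar* if it is finitely generated and its transcendence degree equals the residual transcendence degree plus the rational rank of $\Gamma_F/\mathbb R$.

A definable function $u$ is *integral* if $u(x)\in\Gamma_F\cup\{-\infty\}$ for every point $x$ over an Abhyankar field $F$. Below, $\varepsilon$ denotes a positive value that is infinitesimal relative to the value group under discussion.

**Lemma 2.4.** *Let $u$ be a definable real function on an affinoid domain $S$ of an affine variety. Suppose that for every morphism from a closed annulus to $S$, the slopes of $u$ along the skeleton are integers. Then $u$ is integral.*

*Proof.* Let $x\in S(F)$, with $F$ Abhyankar. By the inertial generation theorem [KK, §3], we have $F\subset K(t,y,\theta)$, where:

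* the values of $t_1,\dots,t_m$ form a basis of $\Gamma_F/\mathbb R$;
* the residues of the $y_j$ are algebraically independent;
* $\theta$ is a root of a monic polynomial $Q$ over the valuation ring of $K(t,y)$, with $|Q'(\theta)|=1$.

Write $x=x(t,y,\theta)$ and $u(x)=\gamma+\sum\alpha_i\log|t_i|$, with $\gamma\in\mathbb R$ and $\alpha_i\in\mathbb Q$.

Replace $t_1$ by any $t_1'$ with $\big|\log|t_1'/t_1|\big|\le\varepsilon$. The coefficients of $Q$ keep their residues, so there is a unique root $\theta'$ with the residue of $\theta$. The substitution $(t_1,\theta)\mapsto(t_1',\theta')$ is an isomorphism of valued fields over $K$. Hence all denominators remain nonzero, the new point lies in $S$, and the formula for $u$ persists.

These conclusions are first-order in $(t,y,\theta,\varepsilon)$. By transfer they hold for some tuple over $K$, with $\varepsilon$ a positive real number. Hensel's lemma then gives a morphism from an annulus with coordinate $t_1'$ to $S$, along which $u$ has slope $\alpha_1$. So $\alpha_1\in\mathbb Z$, and likewise for the other $\alpha_i$. ∎

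## 3. Proof of Theorem C

### 3.1. Plurisubharmonic functions

Let $Y=V\times(\mathbb P^1)^b$, with $V$ closed in an affine space. For a polynomial $P$ of degree at most $D_i$ in the $i$-th coordinate, put
$$\|P\|=|P|\prod\max(1,|x_i|)^{-D_i},$$
where the product runs over the projective coordinates.

A *Fubini–Study* (FS) function of multidegree $(N_i)$ is a function $\frac1n\log\max_j\|P_j\|$, with finitely many $P_j$ and $D_i=nN_i$. A function $u$ is *plurisubharmonic* (psh) of that multidegree if, on each compact set, $e^u$ is a uniform limit of exponentials of such functions. Degrees can always be increased.

We say that $u$ has *level $N$* if it is definable, it is psh of degree $N$ in each variable, and $Nu$ is integral.

**Convention.** In this section each function stands for a family. "Bounded" integers are bounded over the family, while constants in $K$ or $\mathbb R$ may vary freely. We write $u\in\mathcal P$ if the family has a common level. We write $\mathcal D$ for the differences $g-u$ with $g,u\in\mathcal P$ and $u$ finite-valued.

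The class $\mathcal P$ is stable under sums, maxima, specialisation of variables, and polynomial substitutions of bounded degree in the affine variables. It is also stable under $u\mapsto\sup_{|\zeta|\le1}u(\cdot,\zeta)$, which is evaluation at a Gauss variable $\zeta$.

A function $u\not\equiv-\infty$ of level $N$ on $\mathbb A^1$ has the form
$$u(x)=c+\sum_Bm_B\log\max(|x-a_B|,\rho_B),\qquad m_B\in\tfrac1N\mathbb Z_{>0},\quad\sum m_B\le N.\tag{1}$$
Here $B$ runs over distinct closed discs with centre $a_B$ and radius $\rho_B\ge0$.

Indeed, being definable and continuous, $u$ is piecewise affine on a finite tree and locally constant off it. It is subharmonic with slopes at most $N$, since these properties pass to limits. Its slopes lie in $\frac1N\mathbb Z$ by integrality. Formula (1) is its Riesz decomposition.

There are at most $N^2$ terms in (1). By transfer, it also holds on fibres over points in algebraically closed valued extensions.

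If $u$ is finite-valued and of degree $e$ on $\mathbb P^1$, then (1) applies to $u+e\log^+|x|$, with $\sum m_B=e$ and all $\rho_B>0$. We call the $B$ the *discs of $u$*. We write $g(B)$ for the value of a function $g$ at the Gauss point of $B$.

**Lemma 3.1.** *Let $u$ be finite-valued of level $N$ on $Y\times\mathbb P^1$. Let $y\in Y(F)$, with $F$ Abhyankar.*

*(a) Each disc of $u(y,\cdot)$ contains a point of degree at most $N^2$ over $F^h$.*

*(b) Put $L=N\cdot(N^2)!$. If $\Gamma_F=\mathbb R$, then $Lu(y,\cdot)=\log\max_j\|P_j\|$ for some $P_j\in F^h[x]$ of degree at most $LN$.*

*Proof.* (a) Choose $a\in B$ of minimal degree over $F^h$. Let $Q$ be its minimal polynomial, and let $n_B$ be the number of roots of $Q$ in $B$. Take a transcendental $x$ with $\log|x-a|=\log\rho_B+\varepsilon$. Then $F(x)$ is Abhyankar.

For a nonzero polynomial $P$, the coefficient of $\varepsilon$ in $\log|P(x)|$ counts the roots of $P$ in $B$. Expand $P\in F^h[x]$ as $\sum P_jQ^j$ with $\deg P_j<\deg Q$. By minimality, no nonzero $P_j$ has a root in $B$. The nonzero terms therefore have the distinct $\varepsilon$-coefficients $jn_B$. So every element of $\Gamma_{F(x)}$ has $\varepsilon$-coefficient in $n_B\mathbb Z$.

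Applying this to $N$ times the function (1) gives $n_B\le N\sum_{B'\subset B}m_{B'}$. The Galois group of $F^h$ permutes the discs and preserves their masses. Summing over the disjoint conjugates of $B$ gives $\deg Q\le N^2$.

(b) Summing over the conjugates $B'$ of $B$, we have
$$\sum_{B'}n_B\log\max(|x-a_{B'}|,\rho_B)=\log\max\big(|Q(x)|,|Q|(B)\big).$$
Here $|Q|(B)\in|K^\times|$, and $n_B$ divides $Lm_B$. Multiply by $Lm_B/n_B$ and add over the orbits. ∎

The next lemma is a form of Kiselman's minimum principle. A function on $Y\times\mathbb A^1$ is *radial* if it depends on the last variable $\lambda$ only through $t=\log|\lambda|$.

**Lemma 3.2.** *Let $g$ be finite-valued, psh and radial. Let $I$ be a compact interval and let $\alpha\in\mathbb Q$. Then $c_\alpha=\min_{t\in I}(g-\alpha t)$ is psh on $Y$, of the same degrees.*

*If $g$ has level $N$, then $c_\alpha\in\mathcal P$ for $\alpha\in\frac1N\mathbb Z\cap[0,N]$, and $g=\max_\alpha(c_\alpha+\alpha t)$ on $Y\times I$, the maximum being over these $\alpha$.*

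*Proof.* Replacing $\lambda$ by $\zeta\lambda$, with $\zeta$ a Gauss variable, makes the approximants radial. They then have the form $\max_k(\phi_k+\alpha_kt)$, with $\phi_k$ FS. By the minimax theorem, the corresponding minimum is
$$\max_\beta\Big(\sum\beta_k\phi_k+\min_{t\in I}\ t\sum\beta_k(\alpha_k-\alpha)\Big),$$
where $\beta$ runs over a simplex. It suffices to use the vertices of the two rational polytopes cut out by the sign of $\sum\beta_k(\alpha_k-\alpha)$. So this function is FS, and $c_\alpha$ is psh.

Suppose $g$ has level $N$. By (1), it is convex in $t$ with the stated slopes, which gives the formula for $g$.

Let $y\in Y(F)$ with $F$ Abhyankar, and let $b+\alpha t$ be an affine piece of $g(y,\cdot)$. Evaluate at $\log|\lambda|=t+\varepsilon$ within this piece. Since $\Gamma_{F(\lambda)}=\Gamma_F\oplus\mathbb Z(t+\varepsilon)$, we get $Nb\in\Gamma_F$. Hence the intercepts, the breakpoints and the values $c_\alpha(y)$ have bounded denominators over $\Gamma_F$. ∎

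**Lemma 3.3.** *Let $g,u\in\mathcal P$ on $Y\times\mathbb P^1$, with $u$ finite-valued. Fix $e$ such that both have degree $e$ in the last variable $x$ and $eu$ is integral. Put $m=\sup_x(g-u)$.*

*There is a finite-valued $w\in\mathcal P$ on $Y$, depending only on $u$ and $e$, such that $m+w\in\mathcal P$. In particular, $\mathcal D$ is stable under suprema over $\mathbb P^1$.*

*Proof.* For finite-valued $h$ of degree $e$, define the fibrewise Deligne pairing
$$\langle h,u\rangle=e\,u(\eta)+\sum_Bm_Bh(B),$$
where the sum is over the discs of $u$. It equals $e\,u(\eta)+e\,h(\eta)+\int h\,\Delta u$, so it is symmetric. It is therefore $e$-Lipschitz in each argument for the supremum norm.

Suppose $h=\frac1n\log\max\|P_j\|$ and $u=\frac1n\log\max\|Q_j\|$. Let $P$ and $Q$ be linear combinations of the $P_j$ and of the $Q_j$ whose coefficients are independent Gauss variables. The roots of $Q$, each with mass $1/n$, project to the measure $\sum m_B\delta_B$. The product formula for the resultant gives
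$$\langle h,u\rangle=n^{-2}\log\|\operatorname{Res}_x(P,Q)\|.$$
This is an FS function of bounded degree on $Y$. Passing to limits, the pairing of definable psh functions is psh of bounded degree.

Put $w=e\langle u,u\rangle$. The radial function
$$\Phi(y,t)=e\langle\max(u,g+t),u\rangle=w+\sum_Be\,m_B\max\big(0,g(B)-u(B)+t\big)$$
is psh. The function $g-u$ is subharmonic away from the Gauss points of the $B$, so $m=\max_B(g(B)-u(B))$. Since $e\,m_B\ge1$, wherever $m\le c$ we have
$$\min_{|t|\le c}(\Phi-t)=w+\max(m,-c).$$
By Lemma 3.2, letting $c\to\infty$, the function $m+w$ is psh of bounded degree.

Both $m$ and $w$ are definable. For integrality, take $y\in Y(F)$ and choose $a\in B$ by Lemma 3.1(a). The index of $\Gamma_F$ in $\Gamma_{F(a)}$ is bounded.

Evaluate $u+e\log^+|x|$ and $g+e\log^+|x|$ at the Gauss points of the discs centred at $a$. The last paragraph of the proof of Lemma 3.2 applies to these functions of the radius, unless the second is identically $-\infty$. The value $\log\rho_B$ is a breakpoint of the first. So $u(B)$ and $g(B)$ have bounded denominators over $\Gamma_F$, and so do $w$ and $m$. ∎

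Let $\mathrm C(d)$ be the assertion of Theorem C for $V=\mathbb A^d$ and all $N$. Formula (1) proves $\mathrm C(1)$.

**Lemma 3.4.** *Assume $\mathrm C(d)$. Let $V$ be a fixed smooth affine variety of dimension $d$, or a varying hypersurface of bounded degree in $\mathbb A^{d+1}$. Then a finite-valued $u\in\mathcal P$ on $V$ is uniformly definable on the part of $V$ in the unit polydisc.*

*Proof.* Take a general linear projection $\pi:V\to\mathbb A^d$ with integral coefficients. It is finite and flat of bounded degree $D$, and $\|z\|=O(\max(1,\|\pi z\|))$ on $V$. Counting multiplicities, put
$$\Sigma(y,t)=\sum_{\pi z=y}\max(u(z),t).$$

For $u=\frac1n\log\max|P_j|$, this equals $\frac1n\log|\operatorname{Norm}_\pi(\zeta_0\lambda^n+\sum\zeta_jP_j)|$, with Gauss variables $\zeta_j$. The growth estimate bounds its degree. The points above $y$ have degree at most $D$, which bounds denominators. Hence $\Sigma\in\mathcal P$.

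For $y\in\mathbb D^d$ and $I$ large, the sum of the $k$ largest values of $u$ on $\pi^{-1}(y)$ is $\min_I(\Sigma-(D-k)t)$. By Lemma 3.2 and $\mathrm C(d)$, the ordered values are continuous and uniformly definable. Apply Lemma 2.1. ∎

It remains to prove that $\mathrm C(d)$ implies $\mathrm C(d+1)$.

### 3.2. The induction step

Write the coordinates as $(z,y,x)\in\mathbb A^{d-1}\times\mathbb A^1\times\mathbb A^1$. We shall recover the given function from its restriction to a hypersurface of bounded degree.

Let $u$ be finite-valued of level $N$. For large $c$, the function
$$f=\max\big(u,(N+1)\log|x|-c\big)-(N+1)\log^+|x|$$
equals $u$ on $\mathbb D^{d+1}$. It is a finite-valued member of $\mathcal P$ on $\mathbb A^d\times\mathbb P^1$. Indeed, the second term of the maximum dominates $u$ and its approximants for large $|x|$, locally uniformly in $(z,y)$.

Multiply $f$ by the bounded integer from Lemma 3.1(b), and let $e$ be its resulting degree in $x$. Take $w$ from Lemma 3.3, applied with $f$ in the role of $u$, and put $h=f-w$. By $\mathrm C(d)$ it suffices to treat $h$.

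Let $W$ be the space of polynomials of degree at most $e$ in $x$, and put $k=\dim W$. The formula
$$\nu_{z,y}(P)=\sup_x\big(\log\|P(x)\|-h(z,y,x)\big)$$
defines the logarithm of a norm on $W$. By Lemma 3.3, it belongs to $\mathcal P$ when $P$ depends polynomially, with bounded degree, on $(z,y)$ and on auxiliary variables.

Let the integer $C\ge1$ bound the degrees in $y$ of the functions $\nu_{z,y}(x^j)$. Put $n=kC$, and let $E=W[y]_{<n}$. For a closed disc $\Delta=\Delta(a,\rho)$ in the $y$-line and $s\in E$, define, omitting $z$,
$$\nu_\Delta(s)=\max_{y\in\Delta}\nu_y(s(y)),\qquad h_\Delta(y,x)=\sup_{s\ne0}\big(\log\|s(y,x)\|-\nu_\Delta(s)\big).$$
Then $h_\Delta\le h$ on $\Delta\times\mathbb P^1$. Measure the difference by
$$\tau(z,a,\rho)=\sup_x\,(h-h_{\Delta(a,\rho)})(a,x)\ \ge0.$$

**Step 1. Fix $z$ and a disc $\Delta$ of radius $\rho>0$. Then $\tau(z,a,\rho)=0$ for $a\in\Delta$ outside finitely many residue classes.**

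After an affine change of $y$, we may assume $\Delta=\mathbb D$. Give $F=K(y)$ the Gauss norm, and let $\kappa$ be the residue field of $K$. The formula for $\nu$ defines $\nu_\eta$ on $W\otimes F$. By (1), it restricts to $\nu_\Delta$ on $E$.

The quotient $\{\nu_\eta\le0\}/\{\nu_\eta<0\}$ is a vector space over $\kappa(y)$. The reduction $\bar E$ of $E$ in it has dimension $kn$ over $\kappa$, since $E$ has an orthonormal basis. Let $k'$ be the dimension of its $\kappa(y)$-span.

If $\nu_\eta(s)=0$, let $\deg\bar s$ be the right derivative at $t=0$ of $\nu(s)$, evaluated at the Gauss point of radius $e^t$. This depends only on the reduction $\bar s$. It satisfies the ultrametric inequality, and $\deg(b\bar s)=\deg b+\deg\bar s$ for $b\in\kappa(y)^\times$.

For $s\in E$, this function of $t$ is convex and nondecreasing, and it is at most $(n-1+C)t+O(1)$ as $t\to\infty$. So $0\le\deg<n+C$ on $\bar E\setminus\{0\}$.

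Within the span of $\bar E$, each quotient $\{\deg<j+1\}/\{\deg<j\}$ has the form $\Lambda/y^{-1}\Lambda$. Here $\Lambda$ is torsion-free of rank $k'$ over the local ring at infinity, so the quotient has dimension at most $k'$. Therefore
$$kn\le k'(n+C).$$
As $n=kC$, this forces $k'=k$.

So $E$ contains an orthonormal basis $s_1,\dots,s_k$ of $W\otimes F$. By density it is also an orthonormal basis of $W\otimes F^h$.

Lemma 3.1(b) gives $h(\eta,\cdot)=\log\max\|P_j\|$ with $P_j\in W\otimes F^h$. Then $\nu_\eta(P_j)\le0$, so the $P_j$ are integral combinations of the $s_i$. Over $\eta$ we obtain $h\le\log\max\|s_i\|\le h_\Delta$. By quantifier elimination, this inequality holds outside finitely many residue classes.

**Step 2. There is $\rho_0\in(0,1)$, depending on the member of the family, with $\tau(z,a,\rho_0)=0$ on $\mathbb D^d$.**

Consider the oscillation of $h$ on $\mathbb D^d\times\mathbb P^1$ when $y$ moves by at most $e^t$. For a finite-valued FS function it vanishes for $t\ll0$. For $h$ it therefore tends to $0$. Being semilinear in $t$, it vanishes at some $t=\log\rho_0$. Now apply Lemma 3.1(b) with $F=K$, using elements of $E$ that are constant in $y$.

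Next define
$$v(z,a,\rho)=\min\sum_{i=1}^{kn}\nu_{\Delta(a,\rho)}(s_i),$$
where the minimum is over bases of $E$ of determinant $1$. By Hadamard's inequality, it is attained exactly at the orthogonal bases.

**Step 3. The functions $\tau$ and $v$ are uniformly definable on $\mathbb D^d\times[\rho_0,1]$.**

The elementary symmetric functions give a surjection $(\mathbb P^1)^{kn-1}\to\mathbb P(E)$, written $\xi\mapsto s_\xi$. Normalise $s_\xi$ to have coefficient norm $1$. Then $\nu_{z,y}(s_\xi(y))\in\mathcal P$.

Substitute $y=a+\lambda\zeta+\lambda_0\zeta'$, where $|\lambda_0|=\rho_0$ and $\zeta,\zeta'$ are Gauss variables. This shows that $\nu_\Delta(s_\xi)$, for $\Delta=\Delta(a,\max(|\lambda|,\rho_0))$, is a finite-valued member of $\mathcal P$ in the variables $(z,a,\lambda,\xi)$.

We have
$$-v=\sup_{\xi_1,\dots,\xi_{kn}}\Big(\log|\det(s_{\xi_i})|-\sum_i\nu_\Delta(s_{\xi_i})\Big).$$
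Repeated use of Lemma 3.3 shows that $v$, $h_\Delta(a,x)$ and then $\tau$ are finite-valued members of $\mathcal D$.

Replacing $\lambda$ by $\zeta\lambda$ writes each of $v$ and $\tau$ as a difference of radial members of $\mathcal P$. Lemma 3.2 and $\mathrm C(d)$ give the claim.

**Step 4. Reduction to boundedly many centres.**

By Step 3, $\tau(z,y,\rho)$ depends only on $\rho$ and on the $|q_l(z,y)|$, for boundedly many polynomials $q_l$ of bounded degree. Let $S(z)$ consist of $0$ and the roots in $\mathbb D$ of the nonzero $q_l(z,\cdot)$. For $y\in\mathbb D(K)$, put
$$\rho(y)=\max\big(\rho_0,\operatorname{dist}(y,S(z))\big).$$

Then $\tau(z,y,\rho(y))=0$. If $\rho(y)=\rho_0$, this is Step 2. Otherwise $|q_l(z,y)|=|q_l(z,y')|$ for all $y'$ outside finitely many residue classes of $\Delta(y,\rho(y))$, and Step 1 applies.

Thus $h(z,y,x)=h_{\Delta(a,\rho(y))}(y,x)$, where $a$ is a point of $S(z)$ nearest to $y$. It now suffices to prove the following.

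**Step 5. The norms $\nu_{\Delta(a,\rho)}$, for $a\in S(z)$ and $\rho_0\le\rho\le1$, are uniformly definable.**

Call $\rho$ *critical* if it is $\rho_0$, $1$, or a breakpoint of $v(z,a,\cdot)$. By Step 3 and quantifier elimination, every critical radius has the form $|q(z,a)/q'(z,a)|^{1/l}$. Here $(q,q',l)$ belongs to a bounded list of polynomials of bounded degree and bounded positive integers.

For $s\in E$, formula (1) for the function $y\mapsto\nu_{z,y}(s(y))$ has fewer than $J$ terms, with $J$ bounded. On a residue class of a disc $\Delta$ that contains none of the centres in (1), this function equals $\nu_\Delta(s)$.

Fix $\theta_1,\dots,\theta_J\in\mathbb D(K)$ with distinct residues. Let $Z$ be the set of points $(z,a+b\theta_j)$, where $z\in\mathbb D^{d-1}$, $a\in S(z)$, $|b|\le1$, and $b^l=q(z,a)/q'(z,a)$ for a triple in the list. For critical $\rho$ we then have
$$\nu_{\Delta(a,\rho)}(s)=\max\{\nu_{z,y}(s(y)):(z,y)\in Z,\ |y-a|\le\rho\}.$$

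The set $Z$ is uniformly definable and has finite fibres over $z$. It has empty interior, so by quantifier elimination it lies in a hypersurface $H\subset\mathbb A^d$ of bounded degree. Apply Lemma 3.4 to $H\times\mathbb A^1$ and $f+e\log^+|x|$, and likewise in the chart $1/x$. This shows that $h$ is uniformly definable on $Z\times\mathbb P^1$. So the norms at critical radii are uniformly definable.

Finally, take two consecutive critical radii. Their norms have a common orthogonal basis $(s_i)$ of determinant $1$. Between these radii, each $\nu_{\Delta(a,\rho)}(s_i)$ is convex in $\log\rho$. Their sum is at least the affine function $v$, with equality at both ends.

Hence each summand is affine and the basis is orthogonal throughout. This defines the intermediate norms from the two critical ones by a fixed first-order formula.

This proves $\mathrm C(d+1)$. Theorem C follows by Lemma 3.4. ∎

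## 4. Generic radii in families

Let $L/K$ be complete and let $F$ be the completion of $L(T)$ for a Gauss norm. Let $M$ be a differential module of rank $r$ over $F$. In a basis, let
$$\Psi(z)=\sum\Psi_kz^k,\qquad\Psi_0=1,$$
be the parallel transport from $T$ to $T(1+z)$.

The generic radii, measured in $z$ and capped at $1$, are written $e^{-f_j}$. We call $f_1\ge\dots\ge f_r\ge0$ the *depths*. A module is *pure* if its depths are all equal.

Put $\omega=-\log|p|/(p-1)$ in residue characteristic $p>0$, and $\omega=0$ otherwise. We use the following facts from [Ke1].

* **(F1)** Depths are additive in exact sequences and invariant under duality. A module is uniquely a direct sum of pure modules of distinct depths (Theorems 10.6.2 and 11.9.2).
* **(F2)** If $|T|=1$ and $M$ is given by $\partial^r+\sum a_k\partial^k$, then the numbers $\max(f_j,\omega)-\omega$ are the $\log^+|b|$, for $b$ a root of $X^r+\sum a_kX^k$ (Christol–Dwork; §6.5).
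* **(F3)** Under pushforward by $T\mapsto T^p$, a depth $f\le\omega$ gives $pf$ once and $p\omega$ with multiplicity $p-1$. A depth $f\ge\omega$ gives $f+(p-1)\omega$ with multiplicity $p$ (Theorem 10.5.1).
* **(F4)** On an annulus, depths are continuous and piecewise affine in $\log|T|$, with slopes in $\frac1{r!}\mathbb Z$. On a disc, $f_1$ is convex, and it vanishes at radius $\rho$ exactly when $M$ is trivial on $|T|<\rho$ (Theorems 11.3.2 and 9.6.1).

The summands in (F1) are stable under the action of any commuting derivation. Indeed, the off-diagonal components of that action are horizontal linear maps between pure modules of different depths.

**Proposition 4.1.** *Let $Y$ be affinoid. Let $M$ carry a connection in the $T$-direction near $\{(y,\eta)\}\subset Y\times\mathbb A^1$. Then $\max(f_j,\epsilon)$ is PL on $Y$ for every real $\epsilon>0$, so $f_j$ is continuous. In residue characteristic $0$, $f_j$ itself is PL.*

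*Proof.* By density, a cyclic vector at $(y_0,\eta)$ can be chosen analytic near that point. It stays cyclic nearby. The coefficients $a_k$ of the resulting operator can be approximated there by quotients of polynomials in $T$. So $y\mapsto\log^+|a_k(y,\eta)|$ is PL. By (F2), $\max(f_j,\omega)$ is PL.

Now let $p>0$ and $\epsilon\le\omega$. By (F3), the depths truncated from below at $\epsilon$ determine those of the pushforward truncated at $p\epsilon$. The resulting map is proper, injective, continuous and semilinear, so its inverse preserves PL functions. Induction gives the result for $\epsilon=\omega/p^m$. ∎

**Proposition 4.2.** *Let $\Delta_{i,n}$ be the largest absolute value of an $i\times i$ minor of the matrix obtained by stacking $\Psi_0,\dots,\Psi_n$. Then*
$$\lim_{n\to\infty}\tfrac1n\log\Delta_{i,n}=f_1+\dots+f_i.$$

*Proof.* The number $\Delta_{i,n}$ is the product of the $i$ largest singular values of the map $v\mapsto\Psi v\bmod z^{n+1}$. A change of basis multiplies $\Psi$ on each side by a bounded power series matrix with bounded inverse. So it changes the singular values by bounded factors.

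By (F1) we may thus assume that $M$ is pure of depth $f$. All singular values lie between $1$ and $e^{nf+o(n)}$. This settles the case $f=0$.

Suppose $f>0$ and fix $e^{-f}<\rho<1$. Over the completion of $F(z)$ for the $\rho$-Gauss norm, the pulled-back module is pure of positive depth. By (F1), it has no horizontal section, and every extension of the trivial module by it splits. So $\nabla$ is bijective, and its inverse is bounded by the open mapping theorem.

Let $\sigma=\sum_{k\le n}\Psi_kvz^k$. Then $\nabla\sigma$ is a bounded series divisible by $z^n$. Hence
$$|v|\le|\sigma|_\rho\le c|\nabla\sigma|_\rho\le c\rho^n|\nabla\sigma|_1\le c'\rho^n|\sigma|_1.$$
All singular values are therefore at least $\rho^{-n}/c'$. Let $\rho\to e^{-f}$. ∎

The next proposition is where integrability enters the proof of Theorem B. Its last step adapts the rotation technique of [KX].

**Proposition 4.3.** *Assume $p>0$, and fix $r$, $\delta>0$ and $C_0\ge0$. There is an integer $q\ge1$ with the following property.*

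*Let $A$ be a closed annulus with coordinate $s$. Let $M$ be a free integrable connection of rank $r$ on $A\times\{|T|\le e^\delta\}$ whose matrix of $s\partial_s$ has norm at most $e^{C_0}$. Let $f_i$ be its depths in the $T$-direction at $\eta$, as functions of $\log|s|$ on the skeleton of $A$. Wherever $f_i>0$, its slopes lie in $\frac1q\mathbb Z$.*

*Proof.* Fix a radius $\sigma$. Let $F$ be the completion of $K(s,T)$ for the $(\sigma,1)$-Gauss norm. Let $F_\tau$ be the completion of $F(h)$ for the $\tau$-Gauss norm. Consider
$$N=\operatorname{Hom}\big(M(s,T),M(s,T+h)\big),$$
with the derivations $\partial_s$ and $\partial_h$. Let $\psi_j(\tau)$ be the depths of $N\otimes F_\tau$ in the $s$-direction.

*A Lipschitz bound.* The transport matrices in the $s$-direction are analytic on $|h|\le e^\delta$, and the $k$-th has norm at most $e^{kC_0}/|k!|$. So $0\le\psi_j\le C_0+\omega$.

By Proposition 4.2, the partial sums of the $\psi_j$ are convex and nondecreasing for $\log\tau\le\delta$. Hence each $\psi_j$ is $C$-Lipschitz in $\log\tau$ for $\tau\le1$, where
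$$C=r^2(C_0+\omega)/\delta.$$

*A summand of small $s$-depth.* Suppose $f=f_i(\sigma)>0$. Let $M'$ be the summand of $M\otimes F$ of $T$-depth $f$, and form $N'$ from $M'$ as $N$ was formed from $M$. It is a summand of $N$ over the ring of bounded power series in $h$ over $F$.

The least $s$-depth of $N'\otimes F_\tau$ is continuous for $\tau<1$, by Proposition 4.2 and convexity. It always equals some $\psi_j(\tau)$, so it is $C$-Lipschitz. It vanishes for $\tau<e^{-f}$, because parallel transport from $T$ to $T+h$ then converges and is killed by $\partial_s$.

Take $\tau=e^{t-f}$ with $0<t<f$. We conclude that $N'\otimes F_\tau$ has a nonzero summand $N''$ of $s$-depth at most $Ct$. This summand is stable under $\partial_h$ and is pure of $h$-depth $t$.

*Restriction to a curve.* Fix a power $a$ of $p$ with $a\ge2C$. Take $t$ so small that $Ct<-\log|p|$. Substitute
$$s=w^a,\qquad h=cw,$$
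where $c$ is a new Gauss variable and $|cw|=\tau$. Then $N$ becomes a connection on an annulus with coordinate $w$, over the completion of $K(T,c)$.

On $N''$, transport from $w$ to $w(1+z)$ consists of transport from $h$ to $h(1+z)$, followed by transport from $s$ to $s(1+z)^a$. For $|z|<e^{-t/2}$ we have
$$|(1+z)^a-1|\le\max(|z|^a,|p|)<e^{-Ct}.$$
So the second transport and its inverse converge on this disc. Every nonzero solution for the first transport has radius exactly $e^{-t}$. Hence $t$ is one of the $w$-depths of $N$.

Keep $c$ fixed and vary $|w|$ slightly. The function $f_i(|w|^a)+\log|cw|$ remains a depth of a connection of rank $r^2$ on an annulus. By (F4), its slopes lie in $\frac1{(r^2)!}\mathbb Z$. Take $q=a\,(r^2)!$. ∎

## 5. Proofs of Theorems B and A

### 5.1. Theorem B

We work near a point $y_0$. By Proposition 4.1, we may assume $p>0$.

**Reduction to a disc.** We use Abhyankar's trick; compare [Ke4]. Over $y_0$, the domain of $M$ contains a set $\{|T|\le1,\ |Q(T)|=1\}$, where $Q$ is monic, nonconstant and integral. We may choose the coefficients of $Q$ analytic near $y_0$. The function
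$$\varphi=T+T^p+Q^{-p}$$
defines a finite flat map $\{Q\ne0\}\to Y\times\mathbb A^1$.

The preimage of $\{y_0\}\times\mathbb D$ is the set above, and $|\partial_T\varphi-1|<1$ there. After shrinking $Y$, properness gives $\delta>0$ such that $\varphi$ is étale and $\varphi_*M$ is defined over $Y\times\{|T|\le e^\delta\}$.

For every $y$ we have $|Q(y,\eta)|\ge1$. So $\varphi$ reduces at $\eta$ to a rational function with derivative $1$, and it maps the generic disc isomorphically onto the generic disc. The depths of $M_y$ therefore occur among those of $(\varphi_*M)_y$. By continuity and Lemmas 2.1 and 2.3, it suffices to treat $\varphi_*M$, which we rename $M$.

A vector bundle on a closed disc is free, and a basis over $y_0$ can be approximated by a basis over a neighbourhood. So we may assume that $M$ is free on $Y\times\{|T|\le e^\delta\}$. We may also assume that $Y=V\cap\mathbb D^n$, with coordinates $z_l$ and $\|z(y_0)\|<\theta'<\theta<1$.

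For $0<\epsilon\le1$, put
$$H_\epsilon=\sum_{j\le i}\max(f_j,\epsilon).$$
These functions are PL and uniformly bounded. They converge uniformly to $f_1+\dots+f_i$. We check the hypotheses of Theorem C.

**Denominators.** For any morphism from an annulus to $Y$, we have $|s\partial_sz_l|\le1$. The $dz_l$ generate $\Omega^1_Y$, so the matrix of $s\partial_s$ is bounded independently of the morphism. By Proposition 4.3 and Lemma 2.4, there is a single $q$ such that every $qH_\epsilon$ is integral.

**Approximation.** By Proposition 4.2, $H_\epsilon$ is the pointwise limit of
$$\phi_m=\max_{0\le j\le i}\big(\tfrac1m\log\Delta_{j,m}+(i-j)\epsilon\big).$$
Expand the minors in $T$. Since $\Delta_{j,m}\ge1$, only finitely many coefficients matter. So $\phi_m=\frac1m\log\max|P_j|\ge0$, for finitely many $P_j\in\mathcal O(Y)$.

Cover $Y$ by finitely many affinoids on each of which $H_\epsilon$ is a rational multiple of $\log|g|$, with $g$ a unit. Then $\phi_m-H_\epsilon$ attains its maximum on their Shilov boundaries, a finite set independent of $m$. So $\max(\phi_m-H_\epsilon)\to0$. By pointwise convergence and compactness, $H_\epsilon$ is a uniform limit of finite maxima of the $\phi_m$.

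**Degrees.** Let $\phi=\frac1m\log\max|P_j|$ be such a finite maximum, with $0\le\phi\le H_\epsilon+1$. Lift the $P_j$ to power series on $\mathbb D^n$ of norm at most $e^{mC}$, with $C$ independent of $\epsilon$ and $\phi$. We may take $C\ge\sup H_\epsilon$.

Choose an integer $N$ with $e^C\theta^N<1$, and truncate these series in total degree $mN$. This does not change $\phi$ where $\|z\|\le\theta$. The truncated function is at most $C+N\log^+\|z\|$ everywhere.

Choose an integer $N'\ge N$ with $N'\log(\theta/\theta')\ge C$. The function $\chi=N'\log(\|z\|/\theta')$ dominates the truncated function where $\|z\|\ge\theta$. Define
$$u_\epsilon=\max(H_\epsilon,\chi)\ \text{ on }Y,\qquad u_\epsilon=\chi\ \text{ on }V^{\rm an}\setminus Y.$$
Then $u_\epsilon$ is definable and psh of degree $N'$, and $qu_\epsilon$ is integral. It equals $H_\epsilon$ where $\|z\|\le\theta'$.

By Theorem C, the $H_\epsilon$ are uniformly definable on this neighbourhood of $y_0$. By Lemmas 2.2 and 2.3, $f_1+\dots+f_i$ is PL there, for every $i$. ∎

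### 5.2. Theorem A

Let $U_0$ be an affinoid neighbourhood in $U$ of a given point, contained in an algebraic chart. Put $Y=X\times\mathbb A^{2d}$ and
$$S=\{(x,a,b)\in Y:\ x\in U_0,\ |a_i|,|b_i|<|\ell_i(x)|\}.$$
Let $\bar S$ be the compact set defined by the weak inequalities.

For $y=(x,a,b)\in S$, let $f_j(y)$ be the depths at $\eta$ of $M$ restricted to the line $T\mapsto x+a+Tb$. Taylor's formula makes these lines an analytic family. By Proposition 4.1, $f_j$ is continuous on $S$.

**The $f_j$ are definable on $S$.** The space
$$Z=\{(y,T,x')\in Y\times\mathbb A^1\times X:\ t(x')=t(x)+a+Tb\}$$
has an étale projection $\pi$ to $Y\times\mathbb A^1$. Pull $M$ back to $Z$ through $x'$. The subset $Z_U=\{x'\in U\}$ is topologically proper over $Y\times\mathbb A^1$, with finite fibres.

Let $y_0\in\bar S$. Étale maps are locally finite. So there are an open neighbourhood $\Omega$ of $(y_0,\eta)$ and an open set $Z'\supset Z_U\cap\pi^{-1}(\Omega)$ that is finite étale over $\Omega$.

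For $y\in S$ near $y_0$, the line gives a section of $Z'$ near $\eta$ in the fibre over $y$. Hence $f_j(y)$ is one of the depths of $\pi_*(M|_{Z'})$ at $y$. These are PL near $y_0$ by Theorem B. Lemma 2.1 and the compactness of $\bar S$ prove the claim.

**Generic radii.** Take $a_i,b_i$ to be independent Gauss variables of absolute value $\rho_i|\ell_i(x)|$. Then $f_j(x,a,b)$ is a continuous definable function of $(x,\log\rho)$. At $\eta$, the line passes through a generic point $x_\rho$ in an independent generic direction $b$.

Consider the initial values of the solutions on this line with radius at least $\theta$. By integrability, this subspace is stable under the $\partial/\partial b_i$. Its reduced echelon basis is therefore constant in $b$.

For an initial value constant in $b$, convergence on the line is equivalent to convergence on $D(x_\rho,\theta\rho)$, by the definition of the Gauss norm. Thus $f_j(x,a,b)=-\log\mathcal R_j(x,\rho)$.

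**The radius of convergence.** With the same $b$, put $\phi(x,\rho)=f_1(x,0,b)$. This function is continuous and definable. By (F4), $M$ is trivial on $D(x,\rho)$ exactly when $\phi(x,\rho)=0$. Polydiscs with some $\rho_i=1$ are handled by exhaustion. This proves part 2, and it shows that $\log R_1$ is definable.

Write $\phi(x,\theta)$ for the value at $\rho=(\theta,\dots,\theta)$, where $\theta<1$. By (F4),
$$\phi(x,\theta)=0\iff\theta\le R_1(x),\qquad R_1(x)\ge\theta\,e^{-r!\,\phi(x,\theta)}.$$
The equivalence shows that $R_1$ is upper semicontinuous, and the inequality shows that it is lower semicontinuous. Lemma 2.3 gives part 1. ∎

The continuity arguments used only Proposition 4.1 and (F4), so they need $M$ only on $U$. They descend to any base field, since base extension of an affinoid is a topological quotient map.

## 6. Proof of Theorem D

Choose increasing positive integers $n_k$ and integers $0\le m_k\le n_k$ such that
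$$(n_{k+1},m_{k+1})\equiv(n_k,m_k)\pmod{p^{n_k^2}}.$$
By taking $n_{k+1}$ large, arrange that every point of $[0,1]$ is a limit point of $\gamma_k=m_k/n_k$.

Let $(\alpha,\beta)\in\mathbb Z_p^2$ be the limit of $(n_k,m_k)$. Then $\alpha\notin\mathbb N$, since otherwise the congruences would give $\alpha=n_k$ for all large $k$.

Put $\partial=\partial_T$. The operator
$$\Theta=e^{-\partial^2/2}=\sum_{k\ge0}(-1)^k(2k-1)!!\,\frac{\partial^{2k}}{(2k)!}$$
satisfies $\|\Theta-1\|<1$ on every closed disc of radius $>1$. So it acts bijectively on the functions on any open disc of radius $>1$. Moreover
$$\Theta(T\partial-\alpha)\Theta^{-1}=T\partial-\partial^2-\alpha=:L.$$

**Part 1.** Choose a series $\varphi=\sum a_kT^{n_k}$ over $\mathbb Q_p$ with radius of convergence $R$. By the congruences, $(T\partial-\alpha)\varphi$ is entire. So is its image $g$ under $\Theta$. The system
$$Lv=cg,\qquad\partial c=0$$
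is a connection of rank $3$ on $\mathbb A^1$, in the unknowns $(v,\partial v,c)$.

On an open disc of radius $>1$, its solutions correspond under $\Theta$ to those of
$$(T\partial-\alpha)\tilde v=c\,(T\partial-\alpha)\varphi.$$

* If the disc does not contain $0$, the solution space has dimension $2$. This is because $(T/T_0)^\alpha$ converges on it, for any point $T_0$ of the disc.
* If the disc contains $0$, then $\tilde v=c\varphi$, because $\alpha\notin\mathbb N$. The dimension is $1$ if the radius is at most $R$, and $0$ otherwise.

At the Gauss point of radius $\rho>1$, this gives $R_2=\rho$ and $R_3=\max(\rho,R)$. By (F1), and by (F2) applied to $L$ after rescaling, $R_1=|p|^{1/(p-1)}/\rho$.

The total height is thus $\log\max(\rho,R)$ plus a constant. If $R\notin p^{\mathbb Q}$, the point of radius $R$ has only two branches, and the outgoing slopes there add up to $1$.

**Part 2.** Let $S$ be the coordinate on $\mathbb G_m$. Take $\varphi=\sum a_kT^{n_k}S^{m_k}$, with
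$$\frac{\log|a_k|}{n_k}=-1-\gamma_k-\frac{\gamma_k^2}2+o(1).$$
The functions $g_1=\Theta(T\partial-\alpha)\varphi$ and $g_2=\Theta(S\partial_S-\beta)\varphi$ are entire, and $(S\partial_S-\beta)g_1=Lg_2$. So
$$Lv=cg_1,\qquad(S\partial_S-\beta)v=cg_2,\qquad dc=0$$
is an integrable connection of rank $3$.

Consider a point $(0,S_0)$ with $\log|S_0|=1+t$, where $0<t<1$. On a polydisc around it of radius $\rho\in(1,|S_0|]$, any solution satisfies $\Theta^{-1}v=c\varphi$. So a nonzero solution exists exactly when $\varphi$ converges there, that is, when
$$\log\rho\le\min_{0\le\gamma\le1}\Big(1+\frac{\gamma^2}2-\gamma t\Big)=1-\frac{t^2}2.$$
Up to the normalising constant, $\log R_3=1-t^2/2$ along this segment. ∎
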